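# Existence of large-amplitude hydraulic falls for the steady water wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady two-dimensional gravity flows over a slowly varying obstacle that are subcritical and exactly free of waves upstream, and supercritical downstream. They solve the full Euler equations with a free surface. Neither the height of the obstacle nor the vorticity is assumed small. The discharge is selected at the crest, and the flow is locally unique. It has a complete asymptotic expansion whose leading term is the classical hydraulic solution. The crest is a singular point like those treated for radiative shocks by Nguyen and by Lattanzio, Mascia, Nguyen, Plaza and Zumbrun.

## 1. Introduction

This paper is about the free boundary problem

$$
\begin{cases}
uu_X+vu_Y+P_X=0,\quad uv_X+vv_Y+P_Y=-1,\quad u_X+v_Y=0, & b(\varepsilon X)<Y<\zeta(X),\\
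v=\varepsilon b'(\varepsilon X)\,u, & Y=b(\varepsilon X),\\
v=\zeta'u,\quad P=0, & Y=\zeta(X).
\end{cases}\tag{1.1}
$$

Here $(u,v)$ is the velocity, $P$ the pressure, $b$ the given bed and $\zeta$ the unknown surface. Gravity and density equal one, and $\varepsilon>0$ is small.

System (1.1) describes water running over a weir. A *hydraulic fall* is a solution that tends to a subcritical parallel stream as $X\to-\infty$ and to a supercritical one as $X\to+\infty$. Open-channel hydraulics asserts that such a flow exists, that it is critical at the crest, and that its discharge is therefore fixed by the upstream head. See Benjamin [2] for flows past obstacles and Garrett and Gerdes [9] for sheared streams.

Hydraulic falls have been computed by Forbes [8] and by Dias and Vanden-Broeck [6], and their stability has been studied numerically by Keeler and Blyth [10]. The computations in [7] show that a transition between the two regimes generally carries a train of waves on the subcritical side. Over a slowly varying bed, long-wave expansions do not detect such waves at any order.

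The closest rigorous results we know are the center manifold reductions of Mielke [14] and Kirchgässner [11]. They require small forcing and a nearly critical Froude number, so the flows they describe have small amplitude. Large-amplitude theories such as Wheeler's [20] concern streams that are supercritical at both ends. Smooth transitions in a gas, where dispersive waves are absent, are treated in [17, 18, 19]. To our knowledge, no hydraulic fall of order-one amplitude has been shown to exist for (1.1), even without vorticity. We construct such flows here.

### 1.1. The height function

We look for flows with $u>0$. Let $\Psi$ be the stream function, with $\Psi=0$ on the bed. Its value $Q>0$ on the surface is the *discharge*. Put $p=\Psi/Q\in[0,1]$. The total head is constant on streamlines:
$$\tfrac12(u^2+v^2)+P+Y=B(p).$$
We prescribe $B$ and treat $Q$ as unknown. The flow is irrotational exactly when $B$ is constant.

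Following Dubreil-Jacotin (see [5]), we write the streamlines as $Y=h(x,p)$, with $x=\varepsilon X$. Set $D=\varepsilon\partial_x=\partial_X$ and $\lambda=Q^2$. Then (1.1) becomes

$$
\begin{cases}
\Pi_p+\lambda D(Dh/h_p)=0, & 0<p<1,\\
\Pi=h, & p=1,\\
h=b(x), & p=0,
\end{cases}
\qquad \Pi:=B(p)-\lambda\,\frac{1+(Dh)^2}{2h_p^2}.\tag{1.2}
$$

Conversely, a solution of (1.2) with $h_p>0$ gives a solution of (1.1) through $u=Q/h_p$, $v=Q\,Dh/h_p$ and $P=\Pi-h$. Indeed, the first line of (1.2) is the vertical momentum equation, and Bernoulli's law then gives the horizontal one.

### 1.2. Structural assumptions and hydraulic profiles

We make three assumptions on the data.

**(S1)** $b\in C^\infty(\mathbb R)$, and $b$ equals a constant $b_\pm$ for $\pm x\ge L$.

**(S2)** $b$ attains its maximum $b_*$ only at $x=0$, and $b''(0)<0$.

**(A1)** $B\in C^\infty([0,1])$ and $B_0:=\min B>b_*$.

Lower crests are allowed on both sides, and $b_+$ may differ from $b_-$. For $\eta<B_0$, put
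$$w(\eta,p)=\big(2(B(p)-\eta)\big)^{-1/2},\qquad G(\eta)=\int_0^1w\,dp .$$
Then $G'=\int w^3\,dp>0$ and $G''>0$. The parallel flows over a flat bed at level $b$ are

$$
H(p)=b+Q\int_0^pw(\eta,p')\,dp',\qquad\text{where}\quad \eta-QG(\eta)=b.\tag{1.3}
$$

Here $\eta$ is the surface level. The Froude number is defined by
$$\mathrm{Fr}^{-2}=\int u^{-2}\,dY=QG'(\eta).$$
The flow is subcritical if $\mathrm{Fr}<1$ and supercritical if $\mathrm{Fr}>1$.

The function $(\eta-b_*)G'-G$ increases strictly on $(b_*,B_0)$ and is negative at $b_*$. It tends to $+\infty$ at $B_0$, because $G'\ge G^3$ and, $B$ being Lipschitz, $G'\to\infty$. Let $\eta_*$ be its zero and set
$$Q_0=1/G'(\eta_*),\qquad \lambda_0=Q_0^2 .$$
The function $\beta(\eta)=\eta-Q_0G(\eta)$ is strictly concave, has its maximum $b_*$ at $\eta_*$, and tends to $-\infty$ as $\eta\to-\infty$. Our last assumption excludes stagnation upstream.

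**(A2)** $\min_{x\le0}b>\lim_{\eta\uparrow B_0}\beta(\eta)$.

The limit is $-\infty$ if $B'$ vanishes at a minimum point of $B$. In particular, (A2) is no restriction for irrotational flow.

Define $\eta_0(x)$ by $\beta(\eta_0)=b(x)$, taking $\eta_0>\eta_*$ for $x<0$ and $\eta_0<\eta_*$ for $x>0$. Equivalently,
$$\operatorname{sgn}(\eta_0-\eta_*)\sqrt{b_*-\beta(\eta_0)}=-\operatorname{sgn}(x)\sqrt{b_*-b(x)}.$$
Both maxima are nondegenerate, so $\eta_0$ is smooth and $\eta_0'(0)<0$.

The **hydraulic profile** $h_0(x,p)$ is (1.3) with $Q=Q_0$, $b=b(x)$ and $\eta=\eta_0(x)$. Its depth is $d(x)=\eta_0-b$. Its Froude number satisfies

$$
\operatorname{sgn}(1-\mathrm{Fr}^{-2}(x))=\operatorname{sgn}x,\qquad (1-\mathrm{Fr}^{-2})'(0)>0.\tag{1.4}
$$

We call $x=0$ the **singular point**. Since $\mathrm{Fr}(\pm L)\ne1$, the parallel flows $h_0(\pm L,\cdot)$ continue to smooth families $H_\pm(\cdot\,;\lambda)$ of parallel flows over $b_\pm$, for $\lambda$ near $\lambda_0$. The flows $H_-$ are subcritical and the flows $H_+$ are supercritical.

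### 1.3. Main result

**Theorem 1.1.** *Assume (S1), (S2), (A1) and (A2). There are $\varepsilon_0,\theta_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.*

*(i) Existence. Problem (1.2) has a smooth solution $(h^\varepsilon,Q_\varepsilon)$ with $\inf h^\varepsilon_p>0$. As $x\to\pm\infty$, the difference $h^\varepsilon-H_\pm(\cdot\,;Q_\varepsilon^2)$ and its derivatives of order at most three tend to zero exponentially.*

*(ii) Expansion. There are numbers $\lambda_i$ and smooth functions $h_i$, $i\ge1$, such that for all $N,j\ge 0$, as $\varepsilon\to0$,*
$$\Big|Q_\varepsilon^2-\sum_{i=0}^N\varepsilon^{2i}\lambda_i\Big|+\Big\|h^\varepsilon-\sum_{i=0}^N\varepsilon^{2i}h_i\Big\|_{C^j(\mathbb R\times[0,1])}=O(\varepsilon^{2N+2}).$$

*(iii) Uniqueness. Let $(h,Q)$ be a smooth solution of (1.2) with*
$$|Q-Q_0|+\sum_{i+l\le3}\sup|D^i\partial_p^l(h-h_0)|\le\theta_0\varepsilon^{3/2}.\tag{1.5}$$
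*If $Dh\to0$ as $x\to-\infty$, uniformly in $p$, then $(h,Q)=(h^\varepsilon,Q_\varepsilon)$.*

Part (iii) imposes no asymptotic condition downstream. It says that every other solution near the hydraulic profile has vertical motion that persists far upstream.

For irrotational flow the obstacle may have any height. The upstream Froude number can therefore be arbitrarily small and the downstream one arbitrarily large. In this case we also justify the weir formula derived formally by Matthew [13].

**Corollary 1.2.** *Let $B$ be constant and $b'''(0)=0$. Let $E=B-b_*$ be the head above the crest and $R=1/(\varepsilon^2|b''(0)|)$ the radius of curvature of the crest. Then*
$$Q_\varepsilon=\Big(\frac{2E}{3}\Big)^{3/2}\Big(1+\frac{22}{81}\,\frac ER+O(\varepsilon^4)\Big).$$

The theorem needs a slowly varying bed. Large obstacles of order-one slope, and the stability of these flows in time, are not treated.

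We take the notion of a singular point from Nguyen's work [15] on planar shocks in hyperbolic–elliptic systems, which builds on [12]. There the multi-dimensional problem is reduced, one transverse frequency at a time, to an ordinary differential equation that is singular at a simple zero of a characteristic speed. The decaying modes at the two ends do not have matching dimensions, and a mode attached to the singular point restores the count. The remaining frequencies are controlled by energy estimates.

Our problem has a similar structure, with vertical modes in place of transverse frequencies. All modes but one are coercive. The remaining mode satisfies a one-dimensional equation that changes type at the singular point (1.4), and it has one condition too many at infinity. Since our system is dispersive, the mode attached to the singular point is an Airy function. Pairing with it shows that the discharge can absorb the extra condition. Using a free parameter to meet a solvability condition against an oscillatory mode is also familiar from Beale [3]. No theorem of [3, 12, 15] is used below.

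Section 2 constructs approximate solutions and the vertical modes. Section 3 solves the one-dimensional problem, and Section 4 inverts the full linearized operator. Section 5 proves a decay estimate for flows without waves. Section 6 proves the main results.

## 2. Approximate solutions and the vertical modes

Constants $C,\theta>0$ are independent of $\varepsilon$. We write
$$\mathcal E(h,\lambda)=\big(\Pi_p+\lambda D(Dh/h_p),\ (\Pi-h)|_{p=1}\big),\qquad a_0=\lambda_0/h_{0p}^3,\qquad e_0=\lambda_0/h_{0p}.$$
Note that $\int_0^1a_0^{-1}\,dp=\mathrm{Fr}^{-2}(x)$.

### 2.1. Expansion through the singular point

**Lemma 2.1.** *There are numbers $\lambda_i$ and smooth functions $h_i$, $i\ge1$, with the following properties. Each $h_i$ vanishes at $p=0$ and is independent of $x$ on $x\le-L$ and on $x\ge L$. The sums $h^N=\sum_{i\le N}\varepsilon^{2i}h_i$ and $\lambda^N=\sum_{i\le N}\varepsilon^{2i}\lambda_i$ satisfy $\mathcal E(h^N,\lambda^N)=O(\varepsilon^{2N+2})$ in every $C^j$.*

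*Proof.* Problem (1.2) depends smoothly on $\varepsilon^2$, and $(h_0,\lambda_0)$ solves it at order zero. For $i\ge1$, the coefficient of $\varepsilon^{2i}$ in $\Pi$ is
$$\Pi_i=a_0h_{ip}-\frac{\lambda_i}{2h_{0p}^2}+r_i .$$
The equations at this order are $\Pi_{ip}=\tilde r_i$ and $\Pi_i(x,1)=h_i(x,1)$. The terms $r_i,\tilde r_i$ depend only on earlier orders. With $\eta_i=h_i(x,1)$, the equations read

$$
a_0h_{ip}=\eta_i+\frac{\lambda_i}{2h_{0p}^2}-r_i-\int_p^1\tilde r_i\,dp'.\tag{2.1}
$$

Divide by $a_0$ and integrate over $(0,1)$. This gives

$$
(1-\mathrm{Fr}^{-2})\,\eta_i=\frac{\lambda_i\,d}{2\lambda_0}+S_i(x),\tag{2.2}
$$

with $S_i$ smooth and known. By (1.4), equation (2.2) has a smooth solution exactly when $\lambda_i=-2\lambda_0S_i(0)/d(0)$. With this choice, (2.1) and $h_i(x,0)=0$ define $h_i$. By induction, all these quantities are independent of $x$ on each flat part of the bed. ∎

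Fix $N\ge1$. Let $\chi_\pm(x)$ be smooth cutoffs, supported in $\pm x\ge L$ and equal to one for $\pm x\ge L+1$. For $\lambda$ near $\lambda_0$, set

$$
\bar h(\lambda)=h^N+\sum_\pm\chi_\pm(x)\big(H_\pm(p;\lambda)-h^N(\pm L,p)\big).\tag{2.3}
$$

Then $\bar h(\lambda)=b$ at $p=0$. For every $\lambda$, the residual $\mathcal E(\bar h(\lambda),\lambda)$ vanishes for $|x|\ge L+1$.

The computation (2.1)–(2.2) shows that the linearized problem for parallel flows is invertible when $\mathrm{Fr}\neq1$. The inverse function theorem then gives $H_\pm(\cdot\,;\lambda^N)-h^N(\pm L,\cdot)=O(\varepsilon^{2N+2})$. Consequently, in every $C^j$,

$$
\bar h(\lambda^N)=h_0+O(\varepsilon^2),\qquad \mathcal E(\bar h(\lambda^N),\lambda^N)=O(\varepsilon^{2N+2}).\tag{2.4}
$$

### 2.2. Vertical modes

On $V=\{\phi\in H^1(0,1):\phi(0)=0\}$, consider the quadratic form
$$\mathfrak q_x(\phi)=\int_0^1a_0\phi_p^2\,dp-\phi(1)^2$$
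relative to the inner product $\int_0^1e_0\phi\tilde\phi\,dp$. Let $-k(x)$ be its lowest eigenvalue and $\psi(x,\cdot)$ the positive normalized eigenfunction. Sturm–Liouville eigenvalues are simple, so $k$ and $\psi$ are smooth. They are independent of $x$ on each flat part of the bed.

**Lemma 2.2.** *We have $\operatorname{sgn}k(x)=-\operatorname{sgn}x$, $k'(0)<0$ and $\psi_p(0,\cdot)>0$. Moreover, uniformly in $x$,*
$$\mathfrak q_x(\phi)\ge\theta\|\phi\|_{H^1(0,1)}^2\qquad\text{whenever }\phi\in V\text{ and }\int_0^1e_0\psi\phi\,dp=0.\tag{2.5}$$

*Proof.* By Cauchy–Schwarz, $\phi(1)^2\le \mathrm{Fr}^{-2}\int a_0\phi_p^2\,dp$, with equality exactly when $a_0\phi_p$ is constant. Together with (1.4), this gives the sign of $k$. It also gives $\psi_p(0,\cdot)=c/a_0$ for some $c>0$. Differentiating the eigenvalue at $x=0$, where it vanishes, we get
$$-k'(0)=\int_0^1a_{0x}\psi_p^2\,dp=-c^2\,(\mathrm{Fr}^{-2})'(0)>0 .$$

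The form $\mathfrak q_x$ is coercive on the hyperplane $\phi(1)=0$. By the min–max principle, its second eigenvalue is uniformly positive. Combining this with $\mathfrak q_x(\phi)\ge\theta\|\phi_p\|_{L^2}^2-C\|\phi\|_{L^2}^2$ proves (2.5). ∎

## 3. The one-dimensional problem

Choose $\mu>0$ large and then $\delta_0>0$ small, so that

$$
2\mu k-k'\ge\theta\quad\text{on }(-\infty,\delta_0].\tag{3.1}
$$

This is possible because $-k'>0$ near $0$ and $k$ has a positive lower bound on $(-\infty,-\delta]$ for each $\delta>0$.

Put $\varpi=\cosh(\mu x)$, and let $\mathcal H^j$ be the space with norm
$$\|\phi\|_j^2=\sum_{i+l\le j}\iint\varpi^2\,|D^i\partial_p^l\phi|^2\,dx\,dp .$$
We use the same notation for functions of $x$ alone. Test functions carry the norm $\|\cdot\|_*$, which is $\|\cdot\|_1$ with $\varpi$ replaced by $1/\varpi$. Its dual norm is denoted $\|\cdot\|_{-1}$.

**Proposition 3.1.** *Let $s\in C_c^\infty(\mathbb R)$ with $s(0)\ne0$. For small $\varepsilon$ and every $F$ with $\|F\|_{-1}<\infty$, the equation*
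$$D^2A+kA=\tau s+F\tag{3.2}$$
*has a unique solution $(A,\tau)\in\mathcal H^1\times\mathbb R$. It satisfies*
$$\varepsilon\|A\|_1+\varepsilon^{1/2}|\tau|\le C\|F\|_{-1}.\tag{3.3}$$

*Proof.* We first reduce to $F\in\mathcal H^0$. By the Lax–Milgram theorem, with test function $\varpi^2A_0$, the equation $(D^2-1)A_0=F$ has a solution with $\|A_0\|_1\le C\|F\|_{-1}$. Then $A-A_0$ solves (3.2) with $F$ replaced by $-(k+1)A_0$. So we may assume $F=f\in\mathcal H^0$ and prove (3.3) with $\|f\|_0$ on the right. In this case $A\in\mathcal H^2$.

*Step 1: energy estimate.* Let $m=e^{-2\mu x}$ and $\ell=\Lambda\vartheta(x)e^{2\mu x}$. Here $\vartheta\ge0$ is smooth, vanishes for $x\le0$, and equals one for $x\ge\delta_0$. Multiply (3.2) by $2mA'-2\ell A$ and integrate. The left side becomes
$$\int(2\mu m+2\ell)(DA)^2+\big(m(2\mu k-k')-2\ell k-\varepsilon^2\ell''\big)A^2\,dx .$$
We have $-\ell k\ge0$ everywhere, and $k\le-\theta$ on $[\delta_0,\infty)$. By (3.1), the integral is therefore at least $\theta\|A\|_1^2$, once $\Lambda$ is fixed large and $\varepsilon$ is small.

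On the right side, the term with $f$ is at most $C\varepsilon^{-1}\|f\|_0\|A\|_1$. In the term with $s$ we write $\int smA'=-\int(sm)'A$, which bounds it by $C|\tau|\|A\|_0$. Hence

$$
\|A\|_1\le C\big(\varepsilon^{-1}\|f\|_0+|\tau|\big).\tag{3.4}
$$

*Step 2: the mode attached to the singular point.* We use Langer's variable [16, Ch. 11],
$$t(x)=\operatorname{sgn}(x)\,\Big|\frac32\int_0^x|k|^{1/2}\,dy\Big|^{2/3}.$$
Since $k$ has a simple zero, $t$ is a smooth increasing diffeomorphism of $\mathbb R$, and $t\,(t')^2=-k$. Set
$$Z=(t')^{-1/2}\operatorname{Ai}(\varepsilon^{-2/3}t).$$
Airy's equation gives
$$D^2Z+kZ=\varepsilon^2rZ,\qquad r=(t')^{1/2}\big((t')^{-1/2}\big)''.$$
The function $r$ is bounded. Indeed $t^{3}$ is the square of an affine function, up to sign, on each flat part of the bed, so $r=O(x^{-2})$ there.

The bound $|\operatorname{Ai}(z)|\le C|z|^{-1/4}$ gives $|Z|\le C\varepsilon^{1/6}|k|^{-1/4}$. Since $|k|^{-1/2}$ is locally integrable,
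$$\|Z/\varpi\|_{L^2}\le C\varepsilon^{1/6}.$$
The Fourier transform of $\varepsilon^{-2/3}\operatorname{Ai}(\varepsilon^{-2/3}\,\cdot)$ is $e^{i\varepsilon^2\omega^3/3}$. So this function tends to the Dirac mass in the sense of distributions, and
$$\int sZ\,dx=\varepsilon^{2/3}\big(s(0)\,t'(0)^{-3/2}+o(1)\big).$$

Now multiply (3.2) by $Z$ and integrate by parts twice. There are no boundary terms, because $A$ and $A'$ decay exponentially while $Z$ and $Z'$ grow at most polynomially. We obtain
$$\tau\int sZ\,dx=\varepsilon^2\int rZA\,dx-\int fZ\,dx .$$
Therefore $\varepsilon^{1/2}|\tau|\le C(\|f\|_0+\varepsilon^2\|A\|_0)$. With (3.4), this proves (3.3) and uniqueness.

*Step 3: existence.* Let $\kappa_\pm=|k(\pm L)|^{1/2}/\varepsilon$. For small $\varepsilon$ we have $\kappa_+>\mu$. Let $Z_0$ be the solution of $D^2Z_0+kZ_0=0$ that equals $e^{-\kappa_+x}$ for $x\ge L$. Both $Z_0$ and $Z_0'$ are bounded on $\mathbb R$.

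We claim that $D^2A+kA=g$ has a solution in $\mathcal H^2$ whenever $g\in\mathcal H^0$ and $\int gZ_0\,dx=0$. For $x\le-L$, define
$$A(x)=\frac1{\varepsilon^2\kappa_-}\int_{-\infty}^x\sin\big(\kappa_-(x-y)\big)\,g(y)\,dy .$$
By Young's inequality, this lies in $\mathcal H^2$ on that half-line. Continue $A$ as a solution on $\mathbb R$.

For $x\ge L$ we have $A=A_1+c_1e^{-\kappa_+x}+c_2e^{\kappa_+x}$. Here $A_1\in\mathcal H^2$ is the convolution of $g\mathbf 1_{x\ge L}$ with $-e^{-\kappa_+|x|}/(2\varepsilon^2\kappa_+)$. Let $x\to+\infty$ in the identity
$$\varepsilon^2(A'Z_0-AZ_0')(x)=\int_{-\infty}^xgZ_0\,dy .$$
This gives $c_2=0$ and proves the claim.

If $\int sZ_0\,dx$ were zero, the claim would give a solution of (3.2) with $\tau=1$ and $f=0$, contrary to (3.3). We can therefore choose $\tau$ with $\int(\tau s+f)Z_0\,dx=0$ and apply the claim. ∎

## 4. Solution operator estimates

Fix $n\ge3$ and $N\ge1$. Let $\mathcal X^n$ be the space of pairs $(\phi,\tau)\in\mathcal H^n\times\mathbb R$ with $\phi|_{p=0}=0$, normed by $\|\phi\|_n+|\tau|$. Let $\mathcal Y^n$ be the space of pairs $(f,g)$ with norm
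$$\|f\|_{n-2}+\inf\{\|\tilde g\|_{n-1}:\tilde g|_{p=1}=g\}.$$
Define
$$\mathcal F(\phi,\tau)=\mathcal E\big(\bar h(\lambda^N+\tau)+\phi,\ \lambda^N+\tau\big).$$

Its derivative at the origin is $\mathcal L(\phi,\tau)=\mathcal L_0\phi+\tau(f^\sharp,g^\sharp)$, where

$$
\mathcal L_0\phi=\Big(\partial_p(a\phi_p-\gamma D\phi)+D(eD\phi-\gamma\phi_p),\ \ (a\phi_p-\gamma D\phi-\phi)|_{p=1}\Big).\tag{4.1}
$$

The coefficients are evaluated at $h=\bar h(\lambda^N)$ and $\lambda=\lambda^N$:
$$a=\frac{\lambda(1+(Dh)^2)}{h_p^3}=a_0+O(\varepsilon^2),\qquad e=\frac\lambda{h_p}=e_0+O(\varepsilon^2),\qquad\gamma=\frac{\lambda\,Dh}{h_p^2}=O(\varepsilon).$$
These bounds hold in every $C^j$.

The pair $(f^\sharp,g^\sharp)$ is supported in $|x|\le L+1$. It equals $(f_0^\sharp,g_0^\sharp)+O(\varepsilon^2)$, where the leading term is smooth and independent of $\varepsilon$. For $|x|\le L$,

$$
f_0^\sharp=-\partial_p\Big(\frac1{2h_{0p}^2}\Big),\qquad g_0^\sharp=-\frac1{2h_{0p}^2}\Big|_{p=1}.\tag{4.2}
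$$

In the variables $(X,p)$, the operator (4.1) is uniformly elliptic, and all derivatives of its coefficients are uniformly bounded. We apply the local regularity estimates for the Dirichlet and conormal problems [1] on cells of unit length, and sum. An $\mathcal H^1$ weak solution of $\mathcal L_0\phi=(f,g)$ with $\phi|_{p=0}=0$ then satisfies

$$
\|\phi\|_n\le C\big(\|(f,g)\|_{\mathcal Y^n}+\|\phi\|_1\big).\tag{4.3}
$$

The same estimate holds for any weight whose logarithmic derivative in $X$ is bounded.

**Proposition 4.1.** *For small $\varepsilon$, the map $\mathcal L:\mathcal X^n\to\mathcal Y^n$ is an isomorphism, and $\|\mathcal L^{-1}\|\le C\varepsilon^{-1}$.*

*Proof.* The weak form of $\mathcal L(\phi,\tau)=(f,g)$ is

$$
\mathfrak a(\phi,\xi)+\tau\langle F^\sharp,\xi\rangle=\langle F,\xi\rangle\qquad\text{for all }\xi\text{ with }\|\xi\|_*<\infty,\ \ \xi|_{p=0}=0.\tag{4.4}
$$

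Here
$$\mathfrak a(\phi,\xi)=\iint\big(a\phi_p\xi_p-\gamma(\phi_pD\xi+\xi_pD\phi)+e\,D\phi\,D\xi\big)\,dx\,dp-\int\phi\,\xi|_{p=1}\,dx,$$
$$\langle F,\xi\rangle=\int g\,\xi|_{p=1}\,dx-\iint f\xi\,dx\,dp,$$
and $F^\sharp$ is defined in the same way from $(f^\sharp,g^\sharp)$. We have $\|F\|_{-1}\le C\|(f,g)\|_{\mathcal Y^n}$ and $\|F^\sharp\|_{-1}\le C$. By (4.3), it suffices to solve (4.4) uniquely with $\|\phi\|_1+|\tau|\le C\varepsilon^{-1}\|F\|_{-1}$.

Decompose
$$\phi=A(x)\psi+\phi^\perp,\qquad \xi=\tilde A(x)\psi+\xi^\perp,\qquad \int_0^1 e_0\psi\phi^\perp dp=\int_0^1 e_0\psi\xi^\perp dp=0 .$$
These projections are bounded in $\|\cdot\|_1$ and $\|\cdot\|_*$, uniformly in $\varepsilon$. We estimate the blocks of $\mathfrak a$ in turn.

*The first mode.* Use $D(A\psi)=\psi\,DA+\varepsilon A\psi_x$. The terms of order $\varepsilon$ in $\mathfrak a(A\psi,\tilde A\psi)$ are symmetric in $A$ and $\tilde A$. They add up to
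$$\varepsilon\int\Gamma\,D(A\tilde A)\,dx=-\varepsilon^2\int\Gamma'A\tilde A\,dx,\qquad\Gamma(x)=\int_0^1\big(e_0\psi\psi_x-\varepsilon^{-1}\gamma\,\psi\psi_p\big)\,dp,$$
and $\Gamma'$ is bounded. Hence

$$
\big|\mathfrak a(A\psi,\tilde A\psi)+\langle D^2A+kA,\tilde A\rangle\big|\le C\varepsilon^2\|A\|_1\|\tilde A\|_*.\tag{4.5}
$$

*The coupling.* The functions $\psi$ and $\xi^\perp$ are orthogonal for $\mathfrak q_x$. Also, $\int e_0\psi\,D\xi^\perp dp=-\varepsilon\int(e_0\psi)_x\,\xi^\perp dp$. The same is true of $\phi^\perp$. Hence

$$
|\mathfrak a(A\psi,\xi^\perp)|\le C\varepsilon\|A\|_1\|\xi^\perp\|_*,\qquad|\mathfrak a(\phi^\perp,\tilde A\psi)|\le C\varepsilon\|\phi^\perp\|_1\|\tilde A\|_*.\tag{4.6}
$$

*The higher modes.* By (2.5) and $|D\varpi|\le\varepsilon\mu\varpi$, for small $\varepsilon$,

$$
\mathfrak a(\phi^\perp,\varpi^2\phi^\perp)\ge\theta\|\phi^\perp\|_1^2.\tag{4.7}
$$

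Test (4.4) with $\xi=\xi^\perp$. By (4.6), (4.7) and the Lax–Milgram theorem, this determines $\phi^\perp$ as a linear function of $(A,\tau,F)$, with

$$
\|\phi^\perp\|_1\le C\big(\|F\|_{-1}+|\tau|+\varepsilon\|A\|_1\big).\tag{4.8}
$$

Next test with $\xi=\tilde A\psi$ and insert this $\phi^\perp$. By (4.5), (4.6) and (4.8), what remains of (4.4) is

$$
D^2A+kA=\tau s+\tilde F,\qquad\|\tilde F\|_{-1}\le C\big(\|F\|_{-1}+\varepsilon^2\|A\|_1+\varepsilon|\tau|\big).\tag{4.9}
$$

Here $\tilde F$ is linear in $(A,\tau,F)$, and
$$s(x)=g_0^\sharp(x)\,\psi(x,1)-\int_0^1f_0^\sharp\,\psi\,dp .$$
The function $s$ is smooth and compactly supported. By (4.2) and Lemma 2.2,
$$s(0)=-\int_0^1\frac{\psi_p}{2h_{0p}^2}(0,p)\,dp<0 .$$

So Proposition 3.1 applies. The part of $\tilde F$ that depends on $(A,\tau)$ has norm at most $C\varepsilon^{1/2}\big(\varepsilon\|A\|_1+\varepsilon^{1/2}|\tau|\big)$. A Neumann series therefore solves (4.9) uniquely, with
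$$\varepsilon\|A\|_1+\varepsilon^{1/2}|\tau|\le C\|F\|_{-1}.$$
Together with (4.8), this is the required bound. ∎

## 5. Nonlinear decay estimate

To prove uniqueness, we must show that a flow without upstream waves belongs to the weighted spaces above. We use the conservation of flow force, introduced into this subject by Benjamin and Lighthill [4]. In this section we work in $(X,p)$ and write $\nabla=(\partial_X,\partial_p)$. We translate $X$ so that the flat part of the bed under consideration is $\pm X\ge0$.

**Proposition 5.1.** *There are $\delta_1,\sigma,C>0$ with the following property. Let $(h,\lambda)$ be a smooth solution of (1.2) over the flat bed $b_\pm$ on $\pm X\ge0$, and put $\phi=h-H_\pm(\cdot\,;\lambda)$. Suppose that*
$$|\lambda-\lambda_0|\le\delta_1,\qquad\sum_{j\le3}\sup|\nabla^j\phi|\le\delta\le\delta_1 .$$
*In the upstream case, suppose also that $h_X\to0$ uniformly as $X\to-\infty$. Then, for $\pm X_0\ge2$,*
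$$\|\phi\|_{H^3((X_0-1,X_0+1)\times(0,1))}\le C\delta e^{-\sigma|X_0|}.\tag{5.1}$$

*Proof.* Write $H=H_\pm(\cdot\,;\lambda)$. Let $\mathcal L_H$ be the operator (4.1) at $(H,\lambda)$. Its coefficients do not depend on $X$, and $\gamma=0$. In this proof, $\mathfrak q,k,\psi,e$ refer to $H$. For small $\delta_1$, (2.5) and the sign of $k$ persist.

Let $|\cdot|_j$ be the $H^j$ norm with weight $\rho=1/\cosh(\sigma(X-X_0))$. Let $\Phi=\vartheta\phi$, where the cutoff $\vartheta(X)$ is supported in $\pm X>0$ and equals one for $\pm X\ge1$. Since $\phi$ is bounded in $C^3$, the norm $|\Phi|_3$ is finite. Put
$$M=\delta|\Phi|_3+\delta e^{-\sigma|X_0|}.$$

The nonlinear terms in (1.2) are smooth functions of $(p,\nabla\phi)$ that vanish to second order at $\nabla\phi=0$, or first derivatives of such functions. The terms produced by the cutoff are supported in $|X|\le1$. Thus $\mathcal L_H\Phi$ has norm at most $CM$ in the $\rho$-weighted version of $\mathcal Y^3$. The elliptic estimate (4.3) gives

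$$
|\Phi|_3\le C(|\Phi|_1+M).\tag{5.2}
$$

Write $\Phi=A\psi+\Phi^\perp$. The two parts decouple exactly under $\mathcal L_H$. Testing with $\rho^2\Phi^\perp$ and using (2.5), we obtain for small $\sigma$

$$
|\Phi^\perp|_1\le CM.\tag{5.3}
$$

Downstream we have $k<0$, so $\mathfrak q$ is coercive on all of $V$. Testing with $\rho^2\Phi$ then gives $|\Phi|_1\le CM$.

Upstream, consider the flow force
$$\mathcal S(X)=\int_0^1\Big(\lambda\frac{1-h_X^2}{2h_p}+(B-h)h_p\Big)\,dp .$$
By (1.2), $\mathcal S'=[(\Pi-h)h_X]_{p=0}^{p=1}=0$ over a flat bed.

Along a sequence tending to $-\infty$, the translates of $h$ converge in $C^2_{\rm loc}$. Since $h_X\to0$, the limit is a parallel flow. It has discharge $\sqrt\lambda$ and is $\delta$-close to $H$, so it equals $H$. Hence $\mathcal S$ equals the flow force of $H$ for every $X$.

Expand this identity in $\phi$. The linear term is $\int_0^1((H(1)-H)\phi)_p\,dp=0$. What is left is
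$$\mathfrak q(\phi)-\int_0^1e\,\phi_X^2\,dp=O\Big(\delta\int_0^1|\nabla\phi|^2\,dp\Big).$$
For $X\le-1$ we have $\phi=\Phi$, and so
$$kA^2+A_X^2\le\mathfrak q(\Phi^\perp)+C\delta\int_0^1|\nabla\Phi|^2\,dp .$$
Here $k>0$. Multiply by $\rho^2$, integrate, and use (5.3). This gives
$$|A|_1\le CM+C\delta^{1/2}|\Phi|_1 .$$
For small $\delta$, we again conclude that $|\Phi|_1\le CM$.

In both cases, (5.2) now yields $|\Phi|_3\le C\delta|\Phi|_3+C\delta e^{-\sigma|X_0|}$. For small $\delta_1$ the first term can be absorbed, and (5.1) follows. ∎

## 6. Nonlinear analysis

*Proof of Theorem 1.1.* Fix $n\ge3$ and $N\ge1$. Rescaling to the variable $X$, and using $\varpi\ge1$, we have

$$
\sum_{i+l\le n-2}\sup|\varpi\,D^i\partial_p^l\phi|\le C\varepsilon^{-1/2}\|\phi\|_n,\qquad\|\phi\tilde\phi\|_{n-1}\le C\varepsilon^{-1/2}\|\phi\|_{n-1}\|\tilde\phi\|_{n-1}.\tag{6.1}
$$

The first component of $\mathcal E$ is the divergence, with respect to $(D,\partial_p)$, of a smooth function of $(p,\lambda,Dh,h_p)$. The second is the trace of such a function minus $h$. Also, $\mathcal F(0,\tau)$ is supported in $|x|\le L+1$ for every $\tau$. By (6.1), $\mathcal F$ is therefore a $C^2$ map from the ball of radius $\varepsilon$ in $\mathcal X^n$ to $\mathcal Y^n$. Together with (2.4), we have
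$$\|\mathcal F''\|\le C\varepsilon^{-1/2}\ \text{ on this ball},\qquad\|\mathcal F(0)\|_{\mathcal Y^n}\le C\varepsilon^{2N+2}.$$

Consider the map $z\mapsto z-\mathcal L^{-1}\mathcal F(z)$ on the ball of radius $\theta_1\varepsilon^{3/2}$. By Proposition 4.1, its Lipschitz constant there is at most $C\varepsilon^{-1}\varepsilon^{-1/2}\theta_1\varepsilon^{3/2}$. This is at most $\tfrac12$ if $\theta_1$ is small. The map moves the origin by at most $C\varepsilon^{2N+1}$. So for small $\varepsilon$, $\mathcal F$ has exactly one zero in this ball, and

$$
\|\phi\|_n+|\tau|\le C\varepsilon^{2N+1}.\tag{6.2}
$$

*Part (i).* Take $(n,N)=(5,1)$, and set
$$Q_\varepsilon^2=\lambda^1+\tau,\qquad h^\varepsilon=\bar h(Q_\varepsilon^2)+\phi .$$
By (6.1) and (6.2), $h^\varepsilon_p$ has a positive lower bound. The same estimates give the exponential convergence to $H_\pm(\cdot\,;Q_\varepsilon^2)$. Problem (1.2) is elliptic, with an oblique condition at $p=1$. Schauder estimates [1] therefore show that $h^\varepsilon$ is smooth.

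*Part (iii).* Let $(h,Q)$ satisfy the hypotheses. With $(n,N)=(3,1)$, put $\tau=Q^2-\lambda^1$ and $\phi=h-\bar h(Q^2)$. Take $\varepsilon$ so small that $\varepsilon^{1/2}\le\theta_0$.

By (1.5) and (2.4), $|\tau|$ and the derivatives $D^i\partial_p^l\phi$, $i+l\le3$, are bounded by $C\theta_0\varepsilon^{3/2}$. This controls the part of $\|\phi\|_3$ over $|x|\le L+2$.

On each flat part of the bed, apply Proposition 5.1 with $\delta=C\theta_0\varepsilon^{3/2}$. The weight $\varpi$ grows like $e^{\varepsilon\mu|X|}$, and $\varepsilon\mu<\sigma/2$ for small $\varepsilon$. Summing (5.1) over cells of unit length gives
$$\|\phi\|_3+|\tau|\le C\theta_0\varepsilon^{3/2}.$$
Fix $\theta_0$ with $C\theta_0\le\theta_1$. Then $(\phi,\tau)$ is the unique zero of $\mathcal F$ in the ball above. So at most one solution satisfies the hypotheses of (iii). The solution $(h^\varepsilon,Q_\varepsilon)$ satisfies them, because for it the left side of (1.5) is $O(\varepsilon^2)$.

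*Part (ii).* Given $N$ and $j$, run the construction with $n=j+5$ and with $N'=N+j+1$ in place of $N$. For small $\varepsilon$, the resulting solution satisfies the hypotheses of (iii). It is therefore $(h^\varepsilon,Q_\varepsilon)$. Since $\partial_x=\varepsilon^{-1}D$, estimates (6.1) and (6.2) give
$$|Q_\varepsilon^2-\lambda^{N'}|+\|h^\varepsilon-h^{N'}\|_{C^j}\le C\varepsilon^{2N'+1/2-j}\le C\varepsilon^{2N+2}.$$
Finally, $h^{N'}-h^N$ and $\lambda^{N'}-\lambda^N$ are $O(\varepsilon^{2N+2})$. ∎

*Proof of Corollary 1.2.* At order $\varepsilon^2$, the terms in (2.1) are
$$r_1=-\frac{\lambda_0h_{0x}^2}{2h_{0p}^2},\qquad\tilde r_1=-\lambda_0\Big(\frac{h_{0x}}{h_{0p}}\Big)_x .$$
Hence
$$S_1=\int_0^1\Big(h_{0p}^3\int_p^1\Big(\frac{h_{0x}}{h_{0p}}\Big)_x dp'+\frac12h_{0p}h_{0x}^2\Big)\,dp .$$

For constant $B$ we have $h_0=b+pd$ and $b+d+\lambda_0/(2d^2)=B$. At the crest, $d=2E/3$ and $\lambda_0=d^3$. Differentiate the relation between $b$ and $d$ two and three times at $x=0$, and use $b'''(0)=0$. This gives
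$$(d')^2=-\frac{d\,b''}3,\qquad d''=-\frac{4b''}9 .$$
Therefore, at $x=0$,
$$S_1=d^2\Big(\frac{b''}2+\frac{d''}3\Big)-\frac{d\,(d')^2}6=\frac{11}{27}\,d^2b''.$$
By (2.2) and Theorem 1.1(ii),
$$\frac{Q_\varepsilon}{Q_0}=1-\varepsilon^2\frac{S_1(0)}{d(0)}+O(\varepsilon^4)=1+\frac{22}{81}\frac ER+O(\varepsilon^4).\qquad∎$$
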